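# On the Intersections of Curves of Bounded Genus with a Fixed Smooth Curve

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

A conjecture of Lang predicts that a surface of general type, or of log general type, carries few curves of small genus. Bogomolov [Bo] proved this when $c_1^2>c_2$, and Chen [Ch] for the complement of a very general plane curve of degree at least 5.

Let $C$ be a smooth irreducible curve on a smooth projective surface $S$, and let $H$ be a very ample divisor. For a curve $D\ne C$, write $g(D)$ for its geometric genus and $n(D)$ for the number of points in the *set* $C\cap D$. Xu [X] proved that if $g(C)>0$, then each linear system contains only finitely many curves with $n(D)=1$ and $g(D)<\frac12(K_S+C)D+1$. His theorem does not limit the linear systems in which such curves occur.

Recently OpenAI [O] obtained degree bounds of Lang's type by means of Witt jets (see [GHX1, §2.1]). Guo, Hou and Xie [GHX2, Theorem 1.3] then showed that, for each $\varepsilon>0$, all but finitely many curves with $g(D)\le1$ satisfy
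$$(K_S+C)D\le 2g(D)-2+\#\nu^{-1}(C)+\varepsilon H\cdot D,$$
where $\nu$ is the normalization of $D$. These results count the *branches* of $D$ along $C$. In Xu's problem any number of branches may pass through one point, and the point is not prescribed.

We prove a bound in terms of points, valid in every class and every genus.

**Theorem 1.** *Let $S,C,H$ be as above.*

*(a) If $K_S+C$ is big, there is a constant $c$ such that every curve $D\neq C$ satisfies*
$$H\cdot D\le (n(D)+2)^c\,g(D)+\exp\big((n(D)+2)^c\big).$$

*(b) Each linear system on $S$ contains only finitely many curves $D\ne C$ with*
$$g(D)<\tfrac12(K_S+C)D+1,\qquad n(D)<\operatorname{gon}(C).\tag{1}$$

*Hence, if $K_S+C$ is big and $H^1(S,\mathcal O_S)=0$, only finitely many curves of each genus satisfy (1), in all linear systems together.*

Here $\operatorname{gon}(C)$ is the gonality, so (b) contains Xu's theorem. Xu also showed that a smooth plane cubic is met in a single point by rational curves of every degree. Curves of higher degree behave in the opposite way.

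**Corollary.** *For $e\ge4$ there are constants $N_e,c_e>0$ such that, for every smooth plane curve $C$ of degree $e$:*

*(i) at most $N_e$ rational or elliptic curves, of all degrees together, meet $C$ in at most $e-2$ points;*

*(ii) every rational or elliptic curve of degree $d\ge3$ meets $C$ in at least $c_e(\log d/\log\log d)^{1-3/e}$ distinct points.*

Tangent lines show that $e-2$ is optimal. The degree bounds come from an inequality that needs no positivity assumption.

**Theorem 2.** *There is a constant $c=c(S,C,H)$ such that, for every integer $r\ge2$ and every curve $D\ne C$ with $H\cdot D\ge r^{cr}$,*
$$\big((K_S+C)D\big)\log r\le (C\cdot D)\log(n(D)+1)+c\,H\cdot D+(2r+1)\max(2g(D)-2,0).$$

In section 3 we show that three natural strengthenings of Theorem 1 are false.

- When $g(C)\ge2$, part (a) fails whenever $K_S+C$ is not big.
- If the genus is not bounded, the curves satisfying (1) can fill infinitely many classes, even for $K_S+C$ ample.
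- The linear bound $H\cdot D\le c\,(g(D)+n(D))$, suggested by the count of branches, fails for every smooth plane curve of degree at least 4.

We do not determine the optimal dependence on $n(D)$.

The use of Witt jets is due to [O], and the jet spaces go back to Greenberg [G] and Buium [Bu]. We know [O] only through the accounts in [GHX1], [GHX2], so we prove everything we need. Section 1 should be regarded as a version of that method. The counting of sections follows Green–Griffiths [GG], Demailly [D] and Cadorel [Ca], and Lemma 3 is modelled on the estimates of Philippon [P] and Faltings [Fa].

For $g(D)\le 1$ and points fixed in advance, boundedness of the degree can also be deduced from [GHX2] by blowing up. Our addition to the method is the local condition (5) below. It handles all contact orders and all positions of the points, at an explicit cost in their number.

The results are over $\mathbb C$, and curves are reduced and irreducible.

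## 1. Jet and multiplicity lemmas

Fix a prime $p$ and an integer $r\ge2$. Let $\mathbb F=\overline{\mathbb F}_p$ and $W=W(\mathbb F)$. For an $\mathbb F$-algebra $R$, let $\mathbb W(R)$ be the ring of Witt vectors $a=(a_0,\dots,a_r)=\sum V^j[a_j]$. A variable with index $j$ has *level* $j$, *degree* $p^j$ and *weight* $jp^j$. For a multi-index we put $|\alpha|=\sum p^j\alpha_j$.

The $j$-th component of a Witt sum is homogeneous of degree $p^j$. That of a product is homogeneous of degree $p^j$ in each factor, and equals $a_0^{p^j}b_j+a_jb_0^{p^j}$ plus terms in variables of lower level. Moreover,
$$[b]\,a=(b^{p^j}a_j)_j,\qquad V^i[a]\,V^j[b]=V^{i+j}[a^{p^j}b^{p^i}].$$
Thus the kernel of $\mathbb W(R)\to R$ is nilpotent, and the multiplicative group of vectors with $a_0=1$ is killed by $p^r$. These rules also give:

**(F)** *If $R_0\subset R_1\subset\cdots$ is a multiplicative filtration of $R$ by $\mathbb F$-subspaces, with $1\in R_0$, then the vectors with $a_j\in R_{jp^j}$ for all $j$ form a $W$-subalgebra of $\mathbb W(R)$.*

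A *chart* is a smooth affine $W$-scheme $\mathcal U$ with étale coordinates $x,y$. Let $U$ be its special fibre and put
$$J(\mathcal U)=\mathcal O(U)[x_1,\dots,x_r,y_1,\dots,y_r].$$
By étaleness there is a unique $W$-algebra map
$$\mathcal O(\mathcal U)\to\mathbb W(J(\mathcal U)),\qquad f\mapsto\underline f=(f_0,\dots,f_r),$$
such that $f_0=f|_U$, $\underline x=(x_j)$ and $\underline y=(y_j)$. It is universal among $W$-algebra maps $\mathcal O(\mathcal U)\to\mathbb W(R)$. Hence $J(\mathcal U)$ is functorial and independent of the coordinates.

**Lemma 1.** *For $j\ge1$, the polynomial $f_j$ has weight at most $jp^j$, and*
$$f_j=(\partial f/\partial x)_0^{p^j}x_j+(\partial f/\partial y)_0^{p^j}y_j+(\text{a polynomial in variables of level}<j).$$

*Proof.* The subalgebra given by (F) for the weight filtration contains $\underline x,\underline y$ and maps onto $\mathcal O(U)$ with nilpotent kernel. By étaleness it contains every $\underline f$.

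Now work modulo $V^{j+1}$, where only levels $\le j$ occur. Let $f^\flat$ be obtained from $\underline f$ by setting $x_j=y_j=0$. The ideal of vectors $V^j[b]$ has square zero, and $f$ acts on it through $f_0^{p^j}$. So $f\mapsto\underline f-f^\flat$ is a derivation into this ideal, and it is determined by its values on $x$ and $y$. *q.e.d.*

Let $\mathcal S$ be a smooth projective surface over $W$ and $\mathcal C$ a smooth relative divisor, with special fibres $S,C$. Use charts that either miss $\mathcal C$ or have $y$ as an equation of $\mathcal C$. In the second case, replace the variables $y_j$ by the components $y_j/y_0^{p^j}$ of $\underline y/[y_0]$.

If $y'=\phi y$ is another equation, then $\underline y'/[y'_0]=(\underline\phi/[\phi_0])(\underline y/[y_0])$. By Lemma 1 and (F), changes of chart therefore preserve the weight filtration. Modulo lower levels, they act on the variables of level $j$ as on a frame of $\mathrm{Fr}^{j*}\Omega$, where $\Omega=\Omega^1_S(\log C)$ and $\mathrm{Fr}$ is the Frobenius.

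So the polynomials of weight $\le m$ form a vector bundle $E_m$ on $S$. Order monomials lexicographically by their numbers $(l_r,\dots,l_1)$ of factors of each level. This filters $E_m$ with graded pieces
$$\bigotimes_{j=1}^r \operatorname{Sym}^{l_j}(\mathrm{Fr}^{j*}\Omega),\qquad \sum jp^jl_j\le m.\tag{2}$$

Next we define a leading term along a curve. Take a chart with coordinates $t,v$ such that $\Gamma=\{v_0=0\}\subset U$ is irreducible. A nonzero $\xi\in\mathcal O_{U,\Gamma}[t_1,\dots,t_r,v_1,\dots,v_r]$ is a sum of terms
$$f\,v_0^{\alpha_0}\cdots v_r^{\alpha_r}\,t_1^{\beta_1}\cdots t_r^{\beta_r},\qquad f\in\mathcal O_{U,\Gamma}^\times,$$
one for each monomial in the variables of positive level that occurs. The *order* $\mu$ of $\xi$ along $\{v=0\}$ is the least value of $|\alpha|$. The *leading term* is the term with $|\alpha|=\mu$ for which $(\alpha_r,\dots,\alpha_0,\beta_r,\dots,\beta_1)$ is lexicographically largest, with $f$ restricted to $\Gamma$. Orders add and leading terms multiply.

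For the leading term put $\tau=|\beta|$ and
$$\theta(\xi)=f|_\Gamma\,(dv\wedge dt)^{\mu}(dt)^{\tau-\mu}.$$
This is a nonzero rational section of $K_U^{\mu}|_\Gamma\otimes K_\Gamma^{\tau-\mu}$.

**Lemma 2.** *The quantities $\mu,\tau,\theta(\xi)$ commute with étale pull-back. They do not change if $t,v$ are replaced, near the generic point of $\Gamma$, by coordinates $t'$ and $v'=\phi v$ with $\phi$ a unit.*

*Proof.* The first assertion is clear. Since $\underline v'=\underline\phi\,\underline v$, the leading term of $v'_j$ is $\phi_0^{p^j}v_j$. By Lemma 1, that of $t'_j$ is $(\partial t'/\partial t)_0^{p^j}t_j$. So the leading exponents are unchanged, and the leading coefficients satisfy $f=f'\phi^\mu(\partial t'/\partial t)^\tau$ on $\Gamma$. This is the required transformation law. *q.e.d.*

For $G\in\mathbb F[z_0,\dots,z_r]$, write $G(z+\epsilon)=\sum G_\alpha(z)\epsilon^\alpha$, using Witt addition. The *multiplicity* of $G$ at $\zeta\in\mathbb W(\mathbb F)$ is the least $|\alpha|$ with $G_\alpha(\zeta)\ne0$. By homogeneity and associativity of addition, $\deg G_\alpha\le\deg G$ and
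$$\operatorname{mult}_\zeta G_\alpha\ge\operatorname{mult}_\zeta G-|\alpha|.$$

**Lemma 3.** *Let $G\neq0$ have degree at most $N$, and let $0<u\le N$. Put $s=r+1$ and $\Theta=s!\,(sN/u)^s$. If $p>\Theta$, then the points $\zeta$ with $\operatorname{mult}_\zeta G>u$ have at most $s2^s\Theta$ distinct first coordinates $\zeta_0$.*

*Proof.* For $0\le i\le s$, let $I_i$ be the ideal generated by the $G_\alpha$ with $|\alpha|\le iu/s$, and let $Z_i$ be its zero set. Then $Z_0\supset\dots\supset Z_s$ and $\dim Z_0<s$. By comparing local dimensions, every $\zeta\in Z_s$ lies on a common irreducible component $Z$ of $Z_i$ and $Z_{i+1}$ for some $i<s$. The generators of $I_i$ have multiplicity $>u/s$ along $Z$. Let $\ell$ be the codimension of $Z$.

Let $\partial_j$ be the invariant derivation that takes the coefficient of $\epsilon_j$. Then
$$\partial_jz_k=0\ \ (k<j),\qquad \partial_jz_j=1,\qquad \partial_jz_{j+1}=-z_j^{p-1}.$$
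For $j<r$, the invariant derivation $\partial_j^p$ lowers degrees by $p^{j+1}$ and sends $z_{j+1}$ to $-(p-1)!=1$. Hence $\partial_j^p=\partial_{j+1}$. If $\partial_0$ were tangent to $Z$, all the $\partial_j$ would be, which is impossible. So there is a set $T$ of $\ell$ indices, **containing $0$**, such that the $\partial_j$ with $j\in T$ give a basis of the generic normal space of $Z$.

The addition map $Z\times\mathbb A^T\to\mathbb A^s$ is étale at the generic point of $Z\times0$. It identifies the completion of $\mathcal O_{\mathbb A^s,Z}$ with $\mathbb F(Z)[[\epsilon_j:j\in T]]$. Counting monomials of degree $\le u/s$ gives
$$\operatorname{length}(\mathcal O_{\mathbb A^s,Z}/I_i)\ge\frac{(u/s)^\ell}{\ell!\,\prod_{j\in T}p^j}.\tag{3}$$

Let $A$ be the set of $j$ for which $z_j|_Z$ is algebraic over $\mathbb F(z_0|_Z,\dots,z_{j-1}|_Z)$. It has $\ell$ elements. Let $\omega_j$ be the forms dual to the $\partial_j$. The $\omega_j|_Z$ with $j\notin T$ are independent. Also $\omega_0,\dots,\omega_k$ span the same space as $dz_0,\dots,dz_k$, whose rank on $Z$ is at most the transcendence degree of $z_0|_Z,\dots,z_k|_Z$. Hence
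$$\#(T\cap[0,k])\ge\#(A\cap[0,k])\quad\text{for all }k.$$
Therefore $\delta(Z)=\sum_{j\in A}j-\sum_{j\in T}j$ is nonnegative, and it vanishes only if $A=T$.

Fix $i$ and $A$. Over the field $\mathbb F(z_j:j\notin A)$, the corresponding components $Z$ are isolated zeros of $I_i$ in $\mathbb A^A$. The substitution $z_j\mapsto z_j^{p^j}$ for $j\in A$ is flat of degree $\prod_{j\in A}p^j$, and it turns the generators into polynomials of ordinary degree $\le N$. Bézout's inequality gives
$$\sum_Z\operatorname{length}(\mathcal O_{\mathbb A^s,Z}/I_i)\le N^\ell\Big/\prod_{j\in A}p^j .$$
With (3), this yields $\sum_Zp^{\delta(Z)}\le\Theta<p$. So there are at most $\Theta$ such components, and each has $A=T\ni0$. Thus $z_0$ is constant on each of them. There are at most $s2^s$ pairs $(i,A)$. *q.e.d.*

The last lemma concerns the pairs $(\alpha,\beta)\in\mathbb N^r\times\mathbb N^r$ with $\sum_{j=1}^r jp^j(\alpha_j+\beta_j)\le m$. Put $h=1+\frac12+\dots+\frac1r$ and $m=(2r+1)u$.

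**Lemma 4.** *As $u\to\infty$, the averages of $(|\alpha|/u-h)^2$ and $(|\beta|/u-h)^2$ over these pairs have limit at most $2$. For $\lambda\ge0$, the average of $\max\big((|\beta|-|\alpha|)/u-\lambda,\,0\big)^2$ has limit at most $2e^{-\lambda}$.*

*Proof.* The point $(jp^j\alpha_j/m,\ jp^j\beta_j/m)_j$ becomes uniformly distributed in the standard $2r$-simplex. A uniform point can be written $(e_1,\dots,e_r,e_1',\dots,e'_r)/\Sigma$, where $e_0,e_j,e_j'$ are $2r+1$ independent exponential variables of mean 1. Their sum $\Sigma$ is independent of the point.

Put $Y=\sum_{j\ge1} e_j/j$ and $Y'=\sum e'_j/j$. The limit of $(|\alpha|,|\beta|)/u$ is then the conditional expectation of $(Y,Y')$ given the point. By Jensen's inequality it suffices to prove the bounds for $(Y,Y')$.

The variable $Y$ has mean $h$ and variance $\sum j^{-2}<2$, and $e^{-Y}$ has mean $1/(r+1)$. The variable $Y'$ is distributed as the maximum of $r$ independent exponentials, so $\Pr(Y'>y)\le re^{-y}$. Hence $\Pr(Y'-Y>y)\le e^{-y}$, and integration gives the last bound. *q.e.d.*

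## 2. Proof of Theorem 1

*Proof of Theorem 1.* We begin with (b), which refines the arguments of [X] and [T]. The curves in a linear system that satisfy (1) form a constructible set. If it is infinite, it contains a nonconstant one-parameter family $D_b$. After base change and shrinking, $D_b|_C=\sum m_iP_i(b)$ with distinct points $P_i(b)$. We may also assume that the normalizations form a smooth family $\mathcal D$, with a dominant map $\nu:\mathcal D\to S$ for which $\nu^{-1}(C)$ is a union of disjoint sections.

By Abel's theorem, $\sum m_i\,\omega(dP_i/db)=0$ for all $\omega\in H^0(K_C)$. If some $P_i$ moved, Riemann–Roch would give $h^0(\sum P_i)\ge2$, contrary to $n(D_b)<\operatorname{gon}(C)$. So $\nu$ contracts each of the sections.

Let $t=0$ be one of them. Take coordinates $x,y$ centred at its image, with $C=\{y=0\}$. Then $\nu^*x$ is divisible by $t$ and $\nu^*y$ is a unit times a power of $t$, so $\nu^*(dx\wedge dy/y)$ is regular. We obtain a nonzero map $\nu^*\mathcal O(K_S+C)\to K_{\mathcal D}$. On a general fibre it gives $(K_S+C)D_b\le2g(D_b)-2$, contradicting (1).

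Next we deduce (a) from Theorem 2. Fix an integer $a>0$ such that $aH\pm(K_S+C)$ and $aH-C$ are very ample. Since $K_S+C$ is big, there is $\eta>0$ with $(K_S+C)D\ge\eta\,H\cdot D$ for all but finitely many $D$. Let $r\ge2$ be the least integer with
$$\eta\log r\ge a\log(n(D)+1)+c+1 .$$
Theorem 2 gives either $H\cdot D<r^{cr}$ or $H\cdot D\le(4r+2)g(D)$. As $r$ is bounded by a fixed power of $n(D)+2$, part (a) follows.

Finally, curves of bounded degree form finitely many algebraic families. When $H^1(S,\mathcal O_S)=0$, they lie in finitely many linear systems. *q.e.d.*

*Proof of Theorem 2.* Put $d=H\cdot D$, $g=g(D)$, $n=n(D)$ and $\lambda=\log(n+1)$. We may assume $(K_S+C)D\ge0$. Keep the integer $a$ chosen above. Constants $c_1,c_2,\dots$ depend only on $(S,C,H)$.

*1. Reduction modulo $p$.* Resolve a rational section of $\mathbb P(\Omega^1_S(\log C))$. This gives a birational morphism $\sigma:S'\to S$ from a smooth surface such that $\sigma^*\Omega^1_S(\log C)$ is an extension of line bundles $L_1,L_2$. Fix a very ample divisor $H'$ on $S'$. These choices do not depend on $D$.

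Let $\nu:\tilde D\to S$ be the normalization. Write $\nu^*C=\sum b_QQ$, and let $P_1,\dots,P_n$ be the points of $C\cap D$. Three general sections of $H$ give a finite map $\pi=(1:z:w):S\to\mathbb P^2$. It is birational on $D$ and étale at the generic point of $D$, and the pencil $w$ has no base point on $D$.

Spread all these data, with the stated properties, over a smooth finitely generated $\mathbb Z$-algebra. For every large $p$ this algebra has a homomorphism to $W$. We obtain smooth $W$-models, written in script letters. The $P_i$ and $Q$ become sections, the $Q$ are disjoint, and $\nu$ maps each section $Q$ onto a section $P_i$.

From now on roman letters denote special fibres. We take $p$ larger than $d$, all the $b_Q$, and the bound required in Lemma 6.

*2. An auxiliary section.* Let $u$ and $hu$ be positive integers. For an integer $\Lambda>0$, put
$$m=(2r+1)u,\qquad L=\Lambda uH-hu\,(K_S+C).\tag{4}$$
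Near $P_i$, choose a chart in which $\mathcal C=\{y=0\}$ and the section $P_i$ is $\{x=y=0\}$. For $b$ prime to $p$, define Witt vectors
$$T=(\underline y/[y_0])^{1/b},\qquad X=\underline x\,T^{-1},$$
where the root is the unique one with $T_0=1$. Both $T$ and $T^{-1}$ are positive powers of $\underline y/[y_0]$. Conversely, $\underline y/[y_0]=T^b$ and $\underline x=XT$. By (F), the monomials $X^\alpha T^\beta$ of weight $\le m$ in the components of positive level form a basis of $E_m$ near $P_i$.

Write a section of $E_m\otimes L$ locally as $\xi=\sum f_{\alpha\beta}X^\alpha T^\beta$, and consider the condition
$$\operatorname{mult}_{P_i}f_{\alpha\beta}\ \ge\ |\beta|-|\alpha|-\lambda bu\qquad\text{for all }\alpha,\beta,\tag{5}$$
where multiplicity is the ordinary one on $S$.

**Lemma 5.** *There is $\Lambda=\Lambda(S,C,H)$ such that, for large $u$, some nonzero $\xi\in H^0(S,E_m\otimes L)$ satisfies (5) for every $i$ and every $b$ among the $b_Q$.*

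Near the generic point of $D$, the image of $\tilde{\mathcal D}$ is a smooth relative curve $\mathcal D$. Thus the order along $\mathcal D$ is defined.

**Lemma 6.** *There is $c_1$ such that, if $d\ge r^{c_1r}$ and $p$ is large (independently of $u$), every nonzero section of $E_m\otimes L$ has order $\mu\le u$ along $\mathcal D$.*

*3. The degree of the leading coefficient.* Assume these lemmas and take such a $\xi$. By Lemma 2, $\theta=\theta(\xi)$ is a nonzero rational section of
$$\nu^*\big(L+\mu(K_S+C)\big)+(\tau-\mu)K_{\tilde D},\qquad 0\le\tau\le m .$$

We bound its poles by local deformations of $\nu$. Let $t$ be an étale coordinate on $\tilde{\mathcal D}$ and $v$ the coordinate on $\mathbb A^1$. Two functions on $\tilde{\mathcal D}\times\mathbb A^1$ that restrict to $\nu^*x,\nu^*y$ on $v=0$ define, étale locally, a map $\Phi$ to $\mathcal S$ extending $\nu$. If $\Phi$ is étale at the generic point of $v_0=0$, then by Lemma 2 we may compute $\theta$ from $\Phi^*\xi$.

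Consider first a point of $\tilde D$ not over $C$. Let $\rho$ be the vanishing order of $d\nu$ there, attained, say, by $d(\nu^*y)$. Take
$$\Phi^*x=\nu^*x+v,\qquad \Phi^*y=\nu^*y .$$
Then $\Phi^*\xi$ is regular, and $\Phi^*(dx\wedge dy)=(d\nu^*y/dt)\,dv\wedge dt$. So $\theta$ has a pole of order at most $\mu\rho$. The Hurwitz formula for $w:\tilde D\to\mathbb P^1$, of degree $d<p$, gives $\sum\rho\le2g-2+2d$.

Now consider a point $Q$ over $P_i$, and put $b=b_Q$. Étale locally, we can choose an equation $t$ of the section $Q$ such that $\nu^*y=t^b$. Since $\nu(Q)=P_i$ over $W$, we have $\nu^*x=t\psi$ with $\psi$ regular. Take
$$\Phi^*x=t(\psi+v),\qquad\Phi^*y=t^b.$$
Then
$$\Phi^*(dx\wedge dy/y)=b\,dv\wedge dt,\qquad\Phi^*T=\underline t/[t_0],\qquad\Phi^*X=[t_0]\,(\underline\psi+\underline v).$$
Hence $\Phi^*(X^\alpha T^\beta)$ is $t_0^{|\alpha|-|\beta|}$ times a regular jet polynomial. Both $\Phi^*x_0$ and $\Phi^*y_0$ are divisible by $t_0$. So (5) shows that $\Phi^*\xi$, and therefore $\theta$, has a pole of order at most $\lambda b_Qu$.

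Since $\sum b_Q=C\cdot D$, taking degrees gives
$$L\cdot D+\mu(K_S+C)D+(\tau-\mu)(2g-2)\ \ge\ -\mu(2g-2+2d)-\lambda u\,C\cdot D .$$
Now use (4), together with $\mu\le u$, $0\le\tau\le m$ and $(K_S+C)D\le ad$. Dividing by $u$, we get
$$h\,(K_S+C)D\le\lambda\,C\cdot D+(\Lambda+a+2)\,d+(2r+1)\max(2g-2,0).$$
As $h\ge\log r$, this proves Theorem 2. *q.e.d.*

It remains to prove the two lemmas.

*Proof of Lemma 5.* Let $\varrho$ be the rank of $E_m$. We have $L_1+L_2=\sigma^*(K_S+C)$. By (2), $\sigma^*(E_m\otimes L)$ is filtered by the line bundles
$$N=\Lambda u\,\sigma^*H+M,\qquad M=(|\alpha|-hu)L_1+(|\beta|-hu)L_2,$$
with $(\alpha,\beta)$ as in Lemma 4. Put $\Delta=(|\alpha|-hu)^2+(|\beta|-hu)^2$. Riemann–Roch gives
$$\chi(N)\ge\tfrac14\Lambda^2u^2-c_2\Delta+O(u).$$

Every line bundle $N'$ on $S'$ has $h^0(N')\le(|N'\cdot H'|+1)^2$, because the multiplicity of an effective divisor at a point is at most its degree. Hence
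$$h^2(N)\le h^0(K_{S'}-M)\le c_3(\Delta+1).$$
Since $\chi$ is additive and $h^2$ is subadditive, Lemma 4 gives
$$h^0(S,E_m\otimes L)\ge\sum_N\big(\chi(N)-h^2(N)\big)\ge\big(\tfrac14\Lambda^2-4c_2-4c_3+o(1)\big)\varrho u^2 .$$
Choose $\Lambda$ so that $\frac14\Lambda^2-4c_2-4c_3\ge2$.

For given $i$ and $b$, the number of linear conditions in (5) is
$$\tfrac12\sum_{\alpha,\beta}\max(|\beta|-|\alpha|-\lambda bu,0)^2+O(\varrho u)\ \le\ \big((n+1)^{-b}+o(1)\big)\varrho u^2,$$
again by Lemma 4. Only finitely many pairs $(i,b)$ occur, and $n\sum_{b\ge1}(n+1)^{-b}=1$ for $n\ge1$. So there are at most $(1+o(1))\varrho u^2$ conditions in all, and a nonzero solution exists. *q.e.d.*

*Proof of Lemma 6.* We push the section down to the plane and restrict it to a line. Let $H_\infty$ be the pull-back of the line at infinity and $R_\pi$ the ramification divisor of $\pi$. Put
$$B=R_\pi+H_\infty+C\sim K_S+C+4H .$$

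Let $x,y$ be the coordinates of any chart. *We claim that, as polynomials in the $z_i,w_i$ with $i\ge1$, the elements $x_j,y_j$ have coefficients with poles at most $3j^2p^jB$.*

Locally $z=z'/\eta$, with $z'$ regular and $\eta$ an equation of $H_\infty$. Apply (F), for the filtration by pole order, to $\underline\eta/[\eta_0]$, whose inverse is one of its positive powers. It follows that $z_j$, as a polynomial in the $x_i,y_i$, has poles at most $(j+1)p^jB\le2jp^jB$. The same holds for $w_j$.

Now solve the equations of Lemma 1 for $x_j,y_j$. The terms of lower level have weight $\le jp^j$. By induction, after substitution they have poles at most $(3(j-1)+2)jp^jB$. The fields $\partial/\partial z,\partial/\partial w$ are regular on $\mathbb P^2$, so the entries of the inverse Jacobian have poles at most $R_\pi$. Their $p^j$-th powers add at most $p^jB$, and the claim follows.

A logarithmic variable adds at most $p^jB$ more. Thus local sections of $E_m$ are polynomials of weight $\le m$ in the $z_j,w_j$, with poles at most $4rmB$.

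By the choice of $a$, there is a nonzero map $L(4rmB)\to\mathcal O(N_1H)$ with $N_1\le c_4r^2u$. It takes a nonzero section $\xi$ of order $\mu$ to a nonzero
$$\xi'\in H^0(S,N_1H)\otimes\mathbb F[z_1,\dots,z_r,w_1,\dots,w_r]$$
of order $\ge\mu$. The norm of $\xi'$ under the finite flat map $\pi$ is a nonzero polynomial $G\in\mathbb F[z_0,\dots,z_r,w_0,\dots,w_r]$ with
$$\deg G\le H^2(N_1+m)\le c_5r^2u .$$
It is divisible by $\xi'$ over $S\setminus H_\infty$, so it too has order $\ge\mu$ along $\mathcal D$. That is, over some open set meeting $D$, it lies in the ideal generated by the monomials of degree $\ge\mu$ in $v_0,\dots,v_r$, where $v$ is an equation of $\mathcal D$.

Choose $\omega\in W$ with general components $\omega_0,\dots,\omega_r$, so that $G(z,\omega)\ne0$. The equation $w=\omega_0$ cuts $D$ transversally in $d$ points of this open set. They have distinct $z$-coordinates, because $\pi|_D$ is birational. By Hensel's lemma they lift to $W$-points of $\mathcal D$ with $w=\omega$.

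Let $\zeta\in W$ be the value of $z$ at one of these points. Near it, $z$ is an étale coordinate on the curve $w=\omega$, and the restriction of $v$ is divisible by $z-\zeta$. Hence $G(z,\omega)$ has multiplicity $\ge\mu$ at $\zeta$. If $\mu>u$ and $p$ is large, Lemma 3 gives
$$d\le s2^s\,s!\,(c_5sr^2)^s,\qquad s=r+1.$$
This is less than $r^{c_1r}$ for a suitable $c_1$. *q.e.d.*

**Remark 1.** The constant in Theorem 2 depends only on $a$ and on the intersection numbers of $\sigma^*H,L_1,L_2,K_{S'},H'$. In an algebraic family of triples $(S,C,H)$, these data can be chosen at a generic point and spread out. By Noetherian induction, one constant serves the whole family.

## 3. Plane curves and the limits of the theorem

*Proof of the Corollary.* Apply Theorem 2 with $H$ a line and $g(D)\le1$. By Remark 1 there is $c=c(e)$ such that
$$(e-3)\log r\le e\log(n(D)+1)+c\qquad\text{whenever }d\ge r^{cr}.$$
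For large $d$, take $r=\lfloor\log d/(c\log\log d)\rfloor$. This gives (ii), after adjusting $c_e$ to cover small $d$.

In particular, the curves in (i) have degree bounded in terms of $e$. Since $\operatorname{gon}(C)=e-1$, they satisfy (1), so they are finite in number. As $C$ varies they form the fibres of a constructible family, and finite fibres of such a family have bounded cardinality. *q.e.d.*

**Proposition 1.** *If $g(C)\ge2$ and $K_S+C$ is not big, there are curves $D$ of arbitrarily large degree with $g(D)$ and $n(D)$ bounded.*

*Proof.* We first find a ruling $S\to B$ whose fibre $F$ has $C\cdot F\in\{1,2\}$. For this we may contract the $(-1)$-curves disjoint from $C$.

If $K_S+C$ is not nef, a negative extremal ray is spanned by a rational curve $R$ with $K_S\cdot R<-C\cdot R\le0$. It is neither a $(-1)$-curve nor a line in $\mathbb P^2$, so it is the fibre of a ruling with $C\cdot R=1$. If $K_S+C$ is nef, it is numerically nonzero because $(K_S+C)C>0$. By log abundance [Fu] it is proportional to the general fibre $F$ of a fibration. Then $K_S\cdot F=-C\cdot F<0$, so $F\cong\mathbb P^1$ and $C\cdot F=2$.

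Suppose $C\cdot F=1$. Trivialize the ruling over an open set $B^\circ$ so that $C=\{y=0\}$. Take the sections $y=f$, where $f\in\mathbb C(B)$ has a single zero, of high order and lying in $B^\circ$.

Suppose $C\cdot F=2$. Fix a section $\Sigma$ and a general point $P\in C$. We have $h^0(\Sigma+kF)\ge2k-O(1)$ and $C\cdot(\Sigma+kF)=2k+O(1)$, and no member of $|\Sigma+kF|$ contains $C$. So some member has contact $2k-O(1)$ with $C$ at $P$, and only $O(1)$ further intersections. The fibre through $P$ meets $C$ again, so it occurs in this member with bounded multiplicity. The horizontal component is therefore a section with the required properties. *q.e.d.*

**Remark 2.** Theorem 1(a) also holds for every plane curve $C$, however singular, whose normalization has genus at least 3 and is not hyperelliptic. Indeed, on an embedded resolution no ruling as above exists, so the adjoint divisor of the strict transform is big. Passing to the resolution increases $n(D)$ by at most a constant.

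The next example uses modular curves, in the spirit of [ACG].

**Proposition 2.** *There is a pair $(S,C)$, with $K_S+C$ ample and $g(C)>0$, on which the curves with $n(D)=1$ and $g(D)<\frac12(K_S+C)D+1$ have unbounded degree.*

*Proof.* The modular curve $X=X(13)$ has genus 50 and 84 cusps. Put $S=X\times X$ and $C=\{\infty\}\times X$. For a prime $q\equiv1\pmod{13}$, map the modular curve of $\Gamma(13)\cap\Gamma_0(q)$ to $S$ by $\tau\mapsto(\tau,q\tau)$. This map is birational onto a curve $D_q$ of bidegree $(q+1,q+1)$.

Multiplication by $q$ preserves each $\Gamma(13)$-class of cusps, so $D_q\cap C=\{(\infty,\infty)\}$. The projections are unramified away from the cusps. Hence
$$2g(D_q)-2\le182(q+1)<197(q+1)=(K_S+C)D_q.\qquad q.e.d.$$

**Proposition 3.** *For every smooth plane curve $C$ of degree $e\ge4$, there are curves $D$ of arbitrarily large degree $d$ with*
$$g(D)+n(D)=O\big(d^{\,1-1/(e-1)}\big).$$

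*Proof.* Projecting from a point of $C$, write its affine equation as a polynomial of degree $s=e-1$ in $y$ over $\mathbb C(x)$. Let $\mathbb C(B)$ be the splitting field and $\lambda_1,\dots,\lambda_s$ the roots. Choose distinct $\gamma_1,\dots,\gamma_{s-1}\in\mathbb C$ over which $B\to\mathbb P^1$ is unramified. Call a value of $x$ *bad* if it is $\infty$ or a $\gamma_i$, or lies under a pole of some $\lambda_i$ or a zero of some $\lambda_i-\lambda_j$.

For large $k$, let $B_k\to B$ be the cover obtained by adjoining all $(x-\gamma_i)^{1/k}$. It has degree $k^{s-1}$ and genus $O(k^{s-1})$. Take general polynomials $f_1,\dots,f_s\in\mathbb C[x]$ of degree $k$, and put
$$z_i=f_i\,(x-\gamma_i)^{1/k}\ \ (i<s),\qquad z_s=f_s,\qquad y=\frac{\sum\lambda_iz_i}{\sum z_i}.$$
Let $D$ be the image of $B_k$ under $(x,y)$. The Galois group of $B_k\to B$ acts on $(z_1:\dots:z_s)$ by all diagonal matrices of $k$-th roots of unity.

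At any given point over a good value of $x$, the values of the $z_i$ vary freely with the $f_i$. So for general $f_i$ the conjugates of $y$ over $B$ are distinct, and $B_k\to D$ has degree at most $s!$. For the same reason, the numerator and denominator of $y$ have no common zero over a good value. The denominator has degree at least $k^s$ and no zero over a bad value. Hence $d\ge k^s/s!$.

Over good values, a point of $B_k$ that maps to $C$ satisfies $y=\lambda_j$ for some $j$, that is,
$$\sum_{i\ne j}(\lambda_i-\lambda_j)z_i=0 .$$
This nonzero function has $O(k^s)$ zeros. It does not involve $z_j$, so these zeros fall into orbits of $k$ points with the same $x$-coordinate. Thus $C\cap D$ lies on $O(k^{s-1})$ lines, and $n(D)=O(k^{s-1})$. *q.e.d.*

*Question.* Is $H\cdot D$ bounded by a polynomial in $g(D)$ and $n(D)$ when $K_S+C$ is big?
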